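\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\OO{\mathcal O}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\I{\mathcal I}
\def\J{\mathcal J}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\m{\mathfrak m}
\def\lie{\mathfrak t}
\def\l{{\underline l}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Divisors on simple abelian varieties]{Singularities of divisors of superpolynomial degree on simple abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

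\begin{abstract}
On every simple complex abelian variety of dimension $g$, the effective divisors in a polarization of degree $<e^{c\sqrt g}$ are normal with rational singularities, and the non-integral effective $\Q$-divisors in the same class are log terminal. Here $c>0$ is an absolute constant. Pareschi proved this for degree $<g$.
\end{abstract}
\maketitle
\setlength{\parskip}{.06in}

A divisor of small degree on a complex abelian variety cannot be very singular. For principal polarizations this was discovered by Koll\'ar, Ein--Lazarsfeld and Hacon (\cite[Theorem 17.13]{Ko}, \cite{EL}, \cite{H}; see \cite{MP} for recent progress). For a simple polarized abelian variety $(A,\l)$ of dimension $g$, Debarre and Hacon \cite{DH} reached the range $\chi(\l)<2\sqrt g-1$, and Pareschi \cite{P} the range $\chi(\l)<g$ that they had conjectured. The later work of Jiang and Liu \cite{JL} relaxes simplicity, but stays within $\chi(\l)\le g$. Here we keep the hypothesis and the conclusions of Pareschi's theorem, and replace the linear bound by one that outgrows every polynomial.

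\begin{theoremalpha}\label{A}
There is an absolute constant $c>0$ with the following property. Let $(A,\l)$ be a simple polarized complex abelian variety of dimension $g\ge2$ with
\[\chi(\l)<e^{c\sqrt g}.\]
\begin{enumerate}
\item Any effective divisor of class $\l$ is prime, normal, and has rational singularities.
\item If $D$ is an effective divisor of class $m\l$, $m\geq 2$, which is not $m$ times a divisor, then $\lfloor\frac1mD\rfloor=0$ and $(A,\frac1mD)$ is log terminal.
\end{enumerate}
For all sufficiently large $g$ one can take $c=1/3000$.
\end{theoremalpha}

The constant is not optimized, and the improvement concerns large $g$. The statement fails in degree $2^{g-1}$, and for $g=3$ it already fails in degree $3$ (Remark \ref{examples}). We do not know whether it holds with a bound exponential in $g$.

Theorem \ref{A} rests on lower bounds for $\chi(\l)$ that depend on the dimension of the bad locus. Let $L$ be a line bundle of class $\l$. For a coherent sheaf $\F$, put $V^i(\F)=\{P\in\mathrm{Pic}^0A\mid H^i(\F\otimes P)\ne0\}$ and $V_{>0}(\F)=\bigcup_{i>0}V^i(\F)$. If $A$ is simple, let $\sigma^2$ be the dimension of the division algebra $\End(A)_\Q$ over its centre. As $\sigma^2$ divides $2g$, we have $\sigma\mid g$ and $\sigma\le\sqrt{2g}$. The first bound sharpens \cite[Theorem B]{P} in small codimension.

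\begin{theoremalpha}\label{B}
Let $A$ be simple, and let $Z\subset A$ be a non-empty subscheme of codimension $q\ge1$, other than a divisor of class $\l$. If $V_{>0}(\I_Z\otimes L)$ is finite or empty, then
\[\chi(\l)\ge 2^{\,g/(q+\sigma-1)}.\]
\end{theoremalpha}

The second is useful in small dimension. The \emph{Gauss degree} $\delta(Y)$ of a subvariety $Y\subset A$ is the number of zeros on $Y_{\rm reg}$ of a general holomorphic one-form of $A$. When we call $Y$ a log canonical centre of a pair, we only require the pair to be log canonical at the generic point of $Y$.

\begin{theoremalpha}\label{C}
Let $Y\subset A$ be a subvariety of dimension $d$, with $0<d<g$.
\begin{enumerate}
\item If $Y$ is a log canonical centre of $(A,\Delta)$, where $\Delta$ is an effective $\Q$-divisor of class $t\l$, then $t^g\chi(\l)\ge\delta(Y)/(d+1)!$.
\item If $A$ is simple and $d<g/2$, then $\delta(Y)\ge(g/2d)^d$.
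\end{enumerate}
\end{theoremalpha}

Equality holds in (1) for smooth divisors of class $\l$. A third bound, Proposition \ref{middle}, covers the intermediate dimensions. None of the three gives enough when the bad locus is very small, for instance a point. In that case we add a small divisor that forces a larger centre to appear (Proposition \ref{enlarge}).

As in \cite{EL}, \cite{DH} and \cite{P}, the starting point is generic vanishing for adjoint and multiplier ideals. We then use reduction modulo $p$ in two ways. The Frobenius endomorphism splits $\l$ into $g/\sigma$ nef real classes, which behave numerically like the factors of a product. Frobenius powers of ideals let us count the derivatives of a divisor along a log canonical centre.

\section{Background on generic vanishing and reduction modulo $p$}

We write $\chi=\chi(\l)$ and $\lie=T_0A$, so that $\lie^*=H^0(\Omega^1_A)$. Suppose that $A$ is simple, and let $f:X\to A$ be a resolution of a subvariety of dimension $d>0$. We need two known facts.
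\begin{itemize}
\item[(F1)] No non-zero decomposable element of $\bigwedge^d\lie^*$ vanishes on $X$ (\cite[Lemma II.12]{R}).
\item[(F2)] $V_{>0}(f_*\omega_X)$ is finite, by the generic vanishing and linearity theorems (\cite{GL1}, \cite{GL2}, \cite[Remark 1.6]{EL}).
\end{itemize}

The following notions make sense over any algebraically closed field. We denote by $N_A$ multiplication by an integer $N$, always prime to the characteristic. A sheaf $\F$ is \emph{GV} if $\operatorname{codim}V^i(\F)\ge i$ for all $i$. Its tensor product with an ample line bundle then has no higher cohomology (\cite[Proposition 3.1]{PP}). Indeed, in any characteristic, the $i$-th cohomology group is the $(g+i)$-th hypercohomology of the Fourier--Mukai transform of $\F$ tensored with a vector bundle. For $i>0$ this vanishes for reasons of support.

We use the twists of \cite{JP}. For a real divisor class $h$, set $\chi(\F\langle h\rangle)=\int\ch(\F)e^h$. For $t\in\Q$, we say that $\F\langle t\l\rangle$ is GV if $N_A^*\F\otimes L^{tN^2}$ is GV for some $N$ with $tN^2\in\Z$. The same then holds for the multiples of $N$.

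\begin{lemma}\label{positive}
If $\F\langle t\l\rangle$ is GV and $h,h_1,\dots,h_k$ are nef real classes, then
$\int\ch(\F)\,e^{t\l+h}\,h_1\cdots h_k\ge0$.
\end{lemma}

\begin{proof}
We may assume that the $h_i$ are very ample, and that $h$ is ample and rational with denominator prime to the characteristic. Take $N$ large and divisible. Twist $N_A^*\F$ by a line bundle of class $N^2(t\l+h)$, and restrict it to the intersection of general divisors of classes $h_1,\dots,h_k$. By the Koszul resolution, this sheaf has no higher cohomology. Its Euler characteristic, divided by $N^{2(g-k)}$, tends to the integral.
\end{proof}

Any finite collection of sheaves, subvarieties and maps on $A$ spreads out over a finitely generated subring of $\C$. A \emph{general specialization} is the geometric fibre $A_0/\overline{\mathbb F}_p$ at a closed point of a prescribed dense open subset of the base. Intersection numbers and dimensions are preserved, as are the GV and Cohen--Macaulay properties. We keep the same names for the specialized objects.

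\begin{proposition}\label{split}
Let $A$ be simple, put $n=g/\sigma$, and fix finitely many sheaves $\F$ and subvarieties $Y$. There are a general specialization $A_0$ and nef classes $\omega_1,\dots,\omega_n\in\mathrm{NS}(A_0)_\R$, with $\sum\omega_i=\l$ and $\omega_i^{\sigma+1}\equiv0$, having the following properties. For $S\subset\{1,\dots,n\}$, write
\[\omega_S=\sum_{i\in S}\omega_i,\qquad \theta_S=\prod_{i\in S}\frac{\omega_i^\sigma}{\sigma!},\qquad c_S(\F)=\int\ch(\F)\,\theta_S.\]
\begin{enumerate}
\item The $\omega_i$ have algebraic coefficients and are permuted by $\mathrm{Gal}(\overline\Q/\Q)$. All the numbers $\int\ch(\F)\prod_i\omega_i^{k_i}/k_i!$ are algebraic integers.
\item For $1\le a\le n$, the product $\prod_{|S|=a}c_S(\F)$ is an integer divisible by $\chi^{\binom{n-1}{a-1}}$.
\item If $0\le k_i\le\sigma$ and $\sum k_i=\dim Y$, then $\int_Y\prod_i\omega_i^{k_i}>0$.
\end{enumerate}
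\end{proposition}

\begin{proof}
We choose $A_0$ by Serre's method of Frobenius tori, as in \cite{Z}. First specialize to a number field without changing the geometric endomorphism ring (\cite[\S1]{N}). Enlarge the field so that the $\ell$-adic monodromy group $G_\ell$ is connected. By \cite{F}, this group is reductive with commutant $\End(A)\otimes\Q_\ell$. So each irreducible constituent of $H^1(A,\overline\Q_\ell)$ occurs $\sigma$ times. These constituents are minuscule (\cite[Corollary 5.11]{Pi}), that is, the weights of each form a single Weyl orbit. Hence there are $2n$ weights, all of multiplicity $\sigma$.

Frobenius elements are Zariski dense in $G_\ell$, and their eigenvalues have bounded degree. We can therefore choose $A_0$ so that its Frobenius $\pi$, over a field with $Q$ elements, has $2n$ eigenvalues of multiplicity $\sigma$, no two of which differ by a root of unity.

Fix $\overline\Q_\ell\cong\C$ and identify the cohomology of $A_0$ with $\bigwedge H$, where $H=H^1(A,\C)$. The semisimple operator $\phi=Q^{-1/2}\pi^*$ on $H$, extended to $\bigwedge H$, fixes $\l$, $\ch(\F)$ and $[Y]$. Its set of eigenvalues is stable under inversion, has even cardinality, and does not contain both $1$ and $-1$. So it consists of $n$ pairs $\lambda_i^{\pm1}$, with eigenspaces $H_i^\pm$.

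The primitive idempotents $\varepsilon_i$ of $\R[\pi+Q/\pi]$ are Rosati-symmetric and are permuted by the Galois group. Put $\omega_i=\varepsilon_i^*\l$. This class is nef, and in cohomology it is the component of $\l$ in $H_i^+\wedge H_i^-$.

Choose a homomorphism $w:\langle\lambda_1,\dots,\lambda_n\rangle\to\Z$ that separates the eigenvalues. It grades $H$, and every $\phi$-invariant class has degree zero.

\emph{Proof of (1) and (2).} Let $O$ be any valuation ring of the field $\C$. Choose a basis $(x_\alpha)$ of $H^1(A,O)$ adapted to the increasing filtration by degree. Let $\bar x_\alpha$ be the component of $x_\alpha$ of highest degree. The two bases of $H$ have the same determinant. A class of degree zero with coefficients in $O$ in the first basis also has coefficients in $O$ in the second, as one sees by taking leading terms.

This applies to $\l$, and to $\ch(\F)$, since Chern characters on a torus are integral. So the $\omega_i$ and their divided powers have coefficients in $O$ in the basis $(\bar x_\alpha)$, and the numbers in (1) lie in $O$. Let $P_i\in O$ be the Pfaffian of $\omega_i$ on $H_i^+\oplus H_i^-$ in this basis. Then $\prod_iP_i$ equals $\chi$ up to a unit, and $\prod_{i\in S}P_i$ divides $c_S(\F)$. The intersection of all the rings $O$ is the ring of algebraic integers, and the product in (2) is Galois invariant. Both assertions follow.

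\emph{Proof of (3).} Let $G\subset GL(H^1(A,\R))$ be the stabilizer of $\l$ and $[Y]$. It contains the circle that defines the Hodge structure. A maximal torus $\mathbb T\subset G$ containing this circle lies in the unitary group of $\l$. Choose linear coordinates $z_\alpha$ which diagonalize $\mathbb T$ and for which $\l=\frac{\sqrt{-1}}2\sum dz_\alpha\wedge d\bar z_\alpha$.

The grading is a cocharacter of $G_\C$. Conjugating it by $G(\C)$ does not change the integral, so we may assume that it lands in $\mathbb T_\C$. Then the $\omega_i$ are sums of the forms $\frac{\sqrt{-1}}2dz_\alpha\wedge d\bar z_\alpha$ over disjoint sets of $\sigma$ indices. Now (F1) gives (3).
\end{proof}

\section{Proof of Theorems \ref{B} and \ref{C}}

\noindent\textbf{Proof of Theorem \ref{B}.}
The sheaves $\I_Z\otimes L$ and $L|_Z$ are GV, and both have positive Euler characteristic (see the beginning of the proof of \cite[Theorem B]{P}). In particular $\chi\ge2$. Let $Y$ be a component of $Z_{\rm red}$ of dimension $d=g-q$. Put $a=\lfloor d/\sigma\rfloor$ and $r=a\sigma$. We may assume that $a\ge1$. Apply Proposition \ref{split} and work on $A_0$. We claim that
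\begin{equation}\label{strict}
c_S(\I_Z\otimes L)>0\quad\text{and}\quad c_S(L|_Z)>0\qquad\text{whenever }|S|=a.
\end{equation}
These two numbers add up to $c_S(L)=\chi$. By the claim and Proposition \ref{split}(2), each has geometric mean at least $\chi^{a/n}$ as $S$ varies. Hence $\chi\ge2\chi^{a/n}$, that is, $\chi\ge2^{g/(g-r)}$. This proves the theorem, because $g-r\le q+\sigma-1$.

For the claim, note that $c_S(\F)=\lim_{x\to\infty}x^{-r}\chi(\F\langle x\omega_S\rangle)$. We approximate $x\omega_S$ by ample classes $h$ with $N^2h$ integral for some $N$. If $\F$ is GV, then $N^{2g}\chi(\F\langle h\rangle)$ is the number of independent sections of $N_A^*\F$ twisted by $N^2h$.

The sheaf $N_A^*(\I_Z\otimes L)$ has at least $N^{2g}$ independent sections. Let $E$ be a divisor of class $\l$ that avoids the associated points of $N_A^{-1}Z$. Vanishing on $E$ imposes $O(N^{2g-2})$ conditions on sections of $N_A^*L$. So for some $N=N_0$ the bundle $\OO(E)$ injects into $N_A^*(\I_Z\otimes L)$. It follows that $\chi((\I_Z\otimes L)\langle h\rangle)\ge\chi(N_0^{-2}\l+h)$ for all $h$ as above. This gives the first inequality in \eqref{strict}.

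Now choose $\beta$ such that $\I_Y\otimes L^\beta$ is globally generated. By Proposition \ref{split}(3), there is an integer $k$ with
\[k\int_Y\omega_S^r\,\l^{d-r}>\beta^{q-1}\int\omega_S^r\,\l^{g-r}.\]
If $h$ is close to $x\omega_S$, no effective divisor of class $N^2(\l+h)$ has multiplicity $\ge k$ along $N_A^{-1}Y$. Otherwise, intersect it with the pull-backs of $q-1$ general members of $|\I_Y\otimes L^\beta|$, and then with $N_A^*(\omega_S^r\l^{d-r})$. As $\omega_S^{r+1}\equiv0$, the result contradicts the choice of $k$.

Thus the sections of a line bundle $\mathcal M$ of class $N^2(\l+h)$ inject into the sections of its bundle of $(k-1)$-jets restricted to $N_A^{-1}Z$. The jet bundle is filtered by $\binom{g+k-1}g$ copies of $\mathcal M$. In the limit,
\[\binom{g+k-1}{g}\,\chi(L|_Z\langle x\omega_S\rangle)\ge\chi(\l+x\omega_S)=(1+x)^r\chi.\]
Since $k$ does not depend on $x$, this proves the second inequality. \qed

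\medskip
\noindent\textbf{Proof of Theorem \ref{C}(1).}
Put $q=g-d$ and $\delta=\delta(Y)$, and assume that $\delta>0$. Let $\partial_1,\dots,\partial_g$ be a general basis of $\lie$. The first $q$ vectors form a basis of the normal space at the generic point of $Y$. In that space
\[\partial_{q+i}\equiv x_i\partial_q\pmod{\partial_1,\dots,\partial_{q-1}},\qquad x_i\in\C(Y),\quad 1\le i\le d.\]
The fibre of $(x_1,\dots,x_d)$ over a general point $(c_1,\dots,c_d)$ is the set of zeros of the one-form with coordinates $(0,\dots,0,1,c_1,\dots,c_d)$. So $\C(Y)$ has degree $\delta$ over $\C(x_1,\dots,x_d)$. Choose $\beta$ such that $\I_Y\otimes L^\beta$ is globally generated, and such that $L^\beta$ has sections $s_1,\dots,s_\delta$ whose restrictions to $Y$ are linearly independent over $\C(x_1,\dots,x_d)$.

Write $\Delta=\frac1b\operatorname{div}(h)$. Let $v$ be a divisorial valuation with centre $Y$ such that $v(\Delta)=a_v$, where $a_v$ is the log discrepancy of $v$ over $A$. Fix a small rational $\epsilon>0$, and pass to a general specialization of large characteristic $p$. Let $(R,\m)$ be the local ring at the generic point of $Y$, and let $K=R/\m$.

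For $f\in R$, we have $f\notin\m^{[p]}$ if and only if the test ideal $\tau(f^{1/p})$ is trivial (\cite[Lemma 2.1]{BMS}). In that case $v(f)\le pa_v$ (\cite[Theorem 3.3]{HW}). Moreover the test ideal of $(1-\epsilon)\Delta$ is the reduction of its multiplier ideal (\cite[Theorem 6.8]{HY}), so it is trivial in $R$. Hence $h^\nu\notin\m^{[p]}$ for $\nu=\lfloor(1-\epsilon)p/b\rfloor$.

Multiply $h^\nu$ by sections of $\I_Y\otimes L^\beta$ for as long as one can stay outside $\m^{[p]}$. By the bound on $v$, this stops after at most $(\epsilon p+b)a_v$ steps. We obtain a section $f$ of a line bundle $\mathcal M$ of class $\kappa\l$, with
\[\kappa\le tp+\beta a_v(\epsilon p+b),\]
which generates the socle of $R/\m^{[p]}$. So $f$ is congruent to a unit times $(z_1\cdots z_q)^{p-1}$, where $z_1,\dots,z_q$ generate $\m$. Under differentiation, $\mathrm{gr}_\m(R/\m^{[p]})$ is therefore free on the generator $f$ over
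\[B=K[\partial_1,\dots,\partial_q]/(\partial_1^p,\dots,\partial_q^p).\]

The enveloping algebra of the Atiyah algebra of $\mathcal M$ is filtered by order, with graded pieces $\Sym^w\lie\otimes\OO$. Since $H^1(L^\beta)=0$, every element of $\Sym^w\lie\otimes H^0(L^\beta)$ is the symbol of a global operator $\mathcal M\to\mathcal M\otimes L^\beta$. Locally this operator is a polynomial of degree $\le w$ in derivations. So it preserves $\m^{[p]}$ and lowers the $\m$-adic order by at most $w$. Apply such operators to $f$ and compare initial forms. This shows that homogeneous symbols with linearly independent images in $B$ give linearly independent sections of $\mathcal M\otimes L^\beta$.

Consider the symbols
\[s_k\,\partial_1^{\alpha_1}\cdots\partial_g^{\alpha_g},\qquad 1\le k\le\delta,\quad \alpha_1,\dots,\alpha_{q-1}<p,\quad \alpha_q+\dots+\alpha_g<p.\]
In $B$, the part of such a symbol of lowest degree in $\partial_1,\dots,\partial_{q-1}$ is
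\[s_k\,x_1^{\alpha_{q+1}}\cdots x_d^{\alpha_g}\;\partial_1^{\alpha_1}\cdots\partial_{q-1}^{\alpha_{q-1}}\,\partial_q^{\alpha_q+\dots+\alpha_g}.\]
These elements are linearly independent over $\overline{\mathbb F}_p$. Therefore
\[(\kappa+\beta)^g\chi=h^0(\mathcal M\otimes L^\beta)\ge\delta\,p^{q-1}\binom{p+d}{d+1}\ge\frac{\delta\,p^g}{(d+1)!}.\]
Let $p\to\infty$, and then $\epsilon\to0$. \qed

\medskip
The second part needs a lemma. It is a Hermitian analogue of the entropy bound for log-concave polynomials in \cite{AOV}.

\begin{lemma}\label{rank}
Let $A$ be simple, let $X$ be a resolution of a subvariety of dimension $d>0$, and let $U\subset\lie^*$ have dimension $u>d$. Then $\bigwedge^dU\to H^0(\omega_X)$ has rank at least $(u/d)^d$.
\end{lemma}

\begin{proof}
We must bound the rank of the Hermitian form $Q(\alpha)=\int_Xi^{d^2}\alpha\wedge\bar\alpha$ on $\bigwedge^dU$. For a basis $(\eta_k)$ of $U$, put $\omega=i\sum\eta_k\wedge\bar\eta_k$ and
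\[\tau=\int_X\omega^d/d!=\sum_{|I|=d}Q(\eta_I).\]
By (F1), $Q$ dominates the square of a norm on decomposable vectors. So $\tau$ is a proper function on an $SL(U)$-orbit of bases. Choose a basis that minimizes it, and declare this basis orthonormal. Then $\tau=\tr Q$, and minimality gives
$\int_Xi\eta\wedge\bar\eta\wedge\omega^{d-1}=\frac1u\int_X\omega^d$ for every unit vector $\eta$.

After a unitary change of basis, any decomposable unit vector is $\alpha=\eta_1\wedge\dots\wedge\eta_d$. Put $\omega'=i\sum_{k\le d}\eta_k\wedge\bar\eta_k$. The Khovanskii--Teissier inequality (\cite[Proposition 5.2]{De}) yields
\[Q(\alpha)=\int_X\frac{\omega'^d}{d!}\le\tau\left(\frac{\int_X\omega'\wedge\omega^{d-1}}{\int_X\omega^d}\right)^{d}=\Big(\frac du\Big)^d\tau.\]
Evaluation at a general point $x\in X$ is proportional to the inner product with a decomposable unit vector $\alpha_x$. Thus $Q=\int_X|\langle\,\cdot\,,\alpha_x\rangle|^2\,\omega^d/d!$, and
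\[\tr Q^2=\int_XQ(\alpha_x)\,\omega^d/d!\le(d/u)^d\tau^2.\]
The rank of $Q$ is at least $(\tr Q)^2/\tr Q^2$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{C}(2).}
Choose a resolution $X\to Y$ on which the Gauss map to the Grassmannian is a morphism. Then $\lie^*\otimes\OO_X\to\Omega^1_X$ factors through a quotient bundle $\mathcal E$ of rank $d$. A general $\xi\in\lie^*$ has exactly $\delta(Y)$ zeros as a section of $\mathcal E$, all reduced. So the middle term of
\[\textstyle\bigwedge^d\lie^*\longrightarrow\mathbb H^d(\bigwedge^\bullet\mathcal E,\wedge\xi)\longrightarrow\mathbb H^d(\Omega_X^\bullet,\wedge\xi)\]
has dimension $\delta(Y)$. The spectral sequence of $(\Omega_X^\bullet,\wedge\xi)$ that starts from the groups $H^j(\Omega_X^i)$ degenerates at $E_2$ (\cite[Proposition 3.7]{GL1}). Hence $\delta(Y)$ is at least the rank of
\begin{equation}\label{quot}
\textstyle\bigwedge^d\lie^*\longrightarrow H^0(\omega_X)/\xi\wedge H^0(\Omega_X^{d-1}).
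\end{equation}
By (F2) and the theorem on derivative complexes (\cite[Corollary 3.3]{GL2}), the complex $(H^0(\Omega_X^\bullet),\wedge\xi)$ is exact in degrees $<d$ for every $\xi\ne0$. So the targets in \eqref{quot} form a vector bundle on $\lie^*\setminus0$, and the rank is largest for general $\xi$. It suffices to bound it for one $\xi\neq0$.

Let $G$ be the Mumford--Tate group of $H^1(A)\oplus H^*(X)$. It respects pull-back and cup product. Let $\mu$ be the cocharacter acting by $z^i$ on $H^{i,j}$, and let $\mathbb T\subset G_\C$ be a maximal torus containing it. The conjugates of $\mu$ under $\mathrm{Aut}(\C)$ and $G(\C)$ generate the reductive group $G_\C$. Hence those that land in $\mathbb T$ generate $\mathbb T$. Each has weights in $[0,k]$ on $H^k(X)$, and weights $0,1$ of multiplicity $g$ on $H^1(A)$.

One of these cocharacters of $\mathbb T$ is not scalar on $\lie^*$. Otherwise $\mathbb T$ has only two weights on $H^1(A)$, each of multiplicity $g$. Some irreducible constituent then occurs $g$ times, so $g^2\le\dim\End(A)_\Q\le2g$. This contradicts $g>2d\ge2$.

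Such a cocharacter splits $\lie^*=U_0\oplus U_1$ into two non-zero weight spaces. Let $U$ be the larger, and take $\xi\ne0$ in the other. If $U=U_1$, then $\bigwedge^dU$ has weight $d$, while $\xi\wedge H^{d-1}(X)$ has weights $\le d-1$. If $U=U_0$, the weights are $0$ and $\ge1$ respectively. In both cases the image of $\bigwedge^dU$ in $H^0(\omega_X)$ injects into the target of \eqref{quot}. Since $\dim U\ge g/2$, Lemma \ref{rank} finishes the proof. \qed

\section{Proof of Theorem \ref{A}}

We first treat centres that are minimal away from a small set. The model for the argument is the upper bound theorem for Gorenstein rings \cite{S}.

\begin{proposition}\label{middle}
Let $A$ be simple and $d_0\geq 1$. Let $\Delta$ be an effective $\Q$-divisor of class $t'\l$, and let $t\ge1$ be rational with $t>t'$. Suppose that, outside a closed set $\Sigma$ of dimension $<d_0$, the pair $(A,\Delta)$ is log canonical with a single log canonical centre $Y$, of dimension $d=g-q$. Let $j\equiv d\pmod\sigma$ with $4d_0\le j\le d$, and put $r=\lfloor(q+j)/(j+\sigma)\rfloor$. Then
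\begin{equation}\label{midbound}
t^g\chi\ge\left(\frac re\Big(\frac{j-d_0}{q+j}\Big)^{5/8}\right)^j.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $r\ge1$. Write $d=a\sigma+j$ and $k=j-d_0$. Let $\F=\OO_A/\J(\Delta)$, and let $\G$ be the direct image of the canonical bundle of a resolution of $Y$. By Nadel vanishing and (F2), all of $\J(\Delta)\langle t\l\rangle$, $\F\langle t\l\rangle$ and $\G$ are GV.

Outside $\Sigma$, the variety $Y$ is normal with rational singularities (\cite{Ka}, \cite[Theorem 7.2]{FG}). So it is Cohen--Macaulay there, with $\F=\OO_Y$ and $\G=\omega_Y$. Also $\ch(\F)=[Y]-\frac12[K_Y]+\cdots$. The intersection of $d_0$ general members of $|L^3|$ misses $\Sigma$. Kawamata's subadjunction theorem \cite[Theorem 1]{Ka}, applied on this intersection, shows that
\begin{equation}\label{subadj}
(t\l\cdot[Y]-[K_Y])\cdot\l^{d_0}\quad\text{is an effective class.}
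\end{equation}
We now pass to the specialization given by Proposition \ref{split}.

\emph{Step 1: a lower bound for the degree.} Let $S,S'$ run over the pairs of disjoint sets of sizes $a$ and $\lceil j/\sigma\rceil$. The numbers $x_{S,S'}=\int_Y\theta_S\,\omega_{S'}^j/j!$ are positive algebraic integers permuted by the Galois group. So their product is at least $1$, and so is the mean of the $x_{S,S'}^{1/j}$. By averaging, we find disjoint sets $S,S_1',\dots,S_r'$ with $\sum_ix_{S,S_i'}^{1/j}\ge r$. The Brunn--Minkowski inequality for nef classes (\cite[\S1.6]{La}) gives
\begin{equation}\label{degree}
\int_Y\theta_S\,\l^j/j!\ge r^j.
\end{equation}

\emph{Step 2: the Hilbert polynomial.} We claim that
\begin{equation}\label{bern}
P(y):=\int\ch(\F)\,e^{(t+y)\l}\,\theta_S\,\l^{d_0}=\sum_{i=0}^kb_i\,y^{k-i}(y+t)^i\quad\text{with all }b_i\ge0.
\end{equation}
By continuity we may replace $\theta_S\l^{d_0}$ by a product of $d-k$ very ample classes. Cut $N_A^{-1}Y$ by general divisors in these classes. The resulting scheme $X_N$ misses $N_A^{-1}\Sigma$, so it is Cohen--Macaulay of pure dimension $k$. Use the Koszul resolutions on $N_A^*\F$ and $N_A^*\G$, together with Serre duality. They give
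\[H^{>0}(X_N,L^s)=0\ \text{ for }s\ge tN^2+O(1),\qquad H^{<k}(X_N,L^s)=0\ \text{ for }s<0.\]

Under a finite projection to $\mathbb P^k$ defined by $L^3$, the sheaf $\OO_{X_N}$ becomes a vector bundle. By Eisenbud--Schreyer \cite[Theorem 0.5]{ES}, its cohomology table is a positive combination of the tables of supernatural bundles. The Hilbert polynomial of such a bundle has $k$ distinct integer roots. Its twist by any other integer has non-zero cohomology in the degree equal to the number of larger roots.

It follows that $s\mapsto\chi(X_N,L^s)$ is a positive combination of monic polynomials with all roots in $[-O(1),tN^2+O(1)]$. Put $s=N^2(t+y)$, rescale, and let $N\to\infty$. Then $P$ lies in the closed cone generated by the products $\prod_{i=1}^k(y+\rho_i)$ with $0\le\rho_i\le t$. Each factor is a convex combination of $y$ and $y+t$, which proves \eqref{bern}.

\emph{Step 3: comparison.} By \eqref{degree}, the leading coefficient $\sum b_i$ is at least $k^{d_0}r^j$. By \eqref{subadj}, the coefficient $t\sum ib_i$ of $y^{k-1}$ is at least $\frac{kt}2\sum b_i$. So Jensen's inequality gives, for $y>0$,
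\[P(y)\ge k^{d_0}r^j\big(y(y+t)\big)^{k/2}\ge k^{d_0}r^jy^{k/2}.\]
Put $g'=q+j=g-a\sigma$, so that $\int e^{x\l}\theta_S=x^{g'}\chi$. Lemma \ref{positive}, applied to $\J(\Delta)$, gives
\[P(y)\le\int e^{(t+y)\l}\,\theta_S\,\l^{d_0}\le (g')^{d_0}(t+y)^{g'}\chi.\]
For $y=k/g'$ we obtain $t^g\chi\ge(r/e)^j(k/g')^{k/2+d_0}$. Finally $k/2+d_0\le5j/8$.
\end{proof}

The next proposition makes a singularity much worse at small cost, without creating log canonical centres of small codimension. Its last step adapts the degeneration to monomial ideals used in \cite{dFEM} and \cite{LZ}.

\begin{proposition}\label{enlarge}
Let $A$ be simple, and let $j\ge1$, $M\ge2$ and $n_0$ be integers with $jM\le n_0<g$. Let $D$ be an effective $\Q$-divisor of class $\l$, log canonical outside a closed set $Z$ of dimension $<n_0$. Suppose that $v(D)\ge a_v$ for some divisorial valuation $v$ centred in $Z$. Then there is an effective $\Q$-divisor $\Delta$ of class $t'\l$, with $t'<1+2/M$, such that $\F=\OO_A/\J(\Delta)$ satisfies
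\[\dim\operatorname{Supp}\F<n_0\qquad\text{and}\qquad h^0(\F\otimes L^{3j})\ge M^{j-1}.\]
\end{proposition}

\begin{proof}
Write $v=\operatorname{ord}_F$ on a log resolution $\mu:X\to A$. Let $b$ be the least vanishing order along $F$ of the pull-back of a regular $n_0$-form, viewed as a section of $\Omega_X^{n_0}(\log F)$. Then $b\le a_v$, and $b\ge1$ because $\dim\mu(F)<n_0$. Put $\epsilon=b/(3Ma_v)$. Choose linear coordinates on $\lie$ such that $dz_1\wedge\dots\wedge dz_{n_0}$ has order exactly $b$, and let $W=\{z_1=\dots=z_{n_0}=0\}$.

\emph{Step 1: a Bergman kernel.} On the universal cover $\lie$, let $H$ be the Hermitian quadratic potential of $\l$. Let $\varphi_D$ be a potential of $D$ such that $\varphi_D-H$ is periodic. (Potentials are normalized so that $\log|f|^2$ corresponds to $\operatorname{div}f$.) Put $\varphi=(1-\epsilon)\varphi_D+\epsilon H$ and
\[K(z)=\sup\Big\{|f(z)|^2\ :\ f\in\OO(z+W),\ \int_{z+W}|f|^2e^{-\varphi}\le1\Big\}.\]
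By H\"ormander's estimates, $K(z)>0$ whenever $e^{-\varphi}|_{z+W}$ is integrable near $z$. Berndtsson's theorem \cite[Theorem 1.1]{Be} says that $\log K$ is plurisubharmonic. A lattice translation changes $\varphi$ and $H$ by the same pluriharmonic function, so $\log K-H$ is periodic. Thus $\log K$ defines a singular metric of semipositive curvature on $L$. Let $\mathfrak b_k$ be the multiplier ideal of its $k$-th power.

The zero set of $\mathfrak b_k$ lies in $\{K=0\}$, and it has dimension $<n_0$. Indeed, on a subvariety of dimension $\ge n_0$, the map $(z_1,\dots,z_{n_0})$ is a submersion at a general point, by (F1). Near that point $e^{-\varphi}$ is integrable. By Fubini's theorem, $K>0$ somewhere on the subvariety.

\emph{Step 2: its order along $F$.} Take coordinates $y$ near a general point of $F=\{y_1=0\}$. The pull-back of $dz_1\wedge\dots\wedge dz_{n_0}$ is $y_1^b$ times a nowhere vanishing logarithmic form. Work in the coordinates $(\log y_1,y_2,\dots,y_g)$. Around any nearby point outside $F$, the translate of $W$ through that point contains a graph of bounded slope over a polydisc of fixed radius in $g-n_0$ of these coordinates.

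On this graph, the Lebesgue measure of $W$ is comparable to $|y_1|^{2(a_v-b)}$ times that of the polydisc. Also $e^{-\varphi}$ is comparable to $|y_1|^{-2(1-\epsilon)v(D)}$. The mean value inequality gives $K=O(|y_1|^{2(b-\epsilon a_v)})$. Consequently
\[v(\mathfrak b_k)\ge k(b-\epsilon a_v)-a_v.\]

By Nadel vanishing and Castelnuovo--Mumford regularity, $\mathfrak b_k\otimes L^{k+3g+1}$ is globally generated. Let $D_1$ be a general member divided by $k+3g+1$. For large $k$ we have $v(D_1)\ge2b/3$. Set
\[\Delta=(1-\epsilon)D+\tfrac2MD_1.\]
By Bertini's theorem, $\J(\Delta)$ is trivial outside $Z$ and the zero set of $\mathfrak b_k$. Every local section $f$ of $\J(\Delta)$ satisfies
\begin{equation}\label{order}
v(f)>v(\Delta)-a_v\ge b/M.
\end{equation}

\emph{Step 3: counting sections.} At a point $x\in\mu(F)$, choose local parameters $u_i=s_i/s_0$ with $s_0,\dots,s_g\in H^0(L^3)$. Number them so that $du=du_1\wedge\dots\wedge du_{n_0}$ has order $b$. The squarefree monomials of degree $j$ in $u_1,\dots,u_{n_0}$ span a space $U$ of sections of $L^{3j}$, of dimension $\binom{n_0}j\ge M^j$.

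Suppose that $U\to\F_x$ has rank $<\frac1M\dim U$. Then fewer than a fraction $1/M$ of these monomials fail to be lexicographic leading terms of elements of the kernel. Choosing $M$ disjoint sets of $j$ variables at random, we find $f_1,\dots,f_M$ in the kernel whose product $f$ has a squarefree leading monomial. By semicontinuity of log canonical thresholds, $(\mathbb A^{n_0},\operatorname{div}f)$ is log canonical at the origin. So $du/f$ is a logarithmic form on a log resolution of this pair. Its pull-back to $X$ is then logarithmic at the generic point of $F$. This says that $v(f)\le b$, contrary to \eqref{order}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{A}.}
It suffices to treat large $g$, with $\chi<e^{\sqrt g/3000}$. After decreasing $c$, the remaining dimensions are covered by \cite[Theorem A]{P}.

On a simple abelian variety, every non-zero effective $\Q$-divisor is ample. A sum of two ample integral classes has degree $\ge2^g$, by the Brunn--Minkowski inequality. As in \cite{DH}, this shows that the divisor in (1) is prime, and that $\lfloor\frac1mD\rfloor=0$ in (2).

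From now on $D$ denotes the $\Q$-divisor of class $\l$ under consideration. Let $\I_Z$ be its adjoint ideal in case (1) and its multiplier ideal in case (2). We must prove that $Z$ is empty (see \cite[Proposition 9.3.48]{La} for the first case). Suppose it is not. Then $Z$ has codimension $\ge2$, and $V_{>0}(\I_Z\otimes L)$ is finite or empty (\cite[proof of Theorem A]{P}).

Set
\[d_0=\Big\lfloor\frac{\sqrt g}{600}\Big\rfloor,\qquad n_0=g-\lceil2000\sqrt g\,\rceil,\qquad M=\Big\lfloor\frac{n_0}{4d_0}\Big\rfloor,\qquad t=1+\frac2M.\]
For large $g$ we have $t^g\le e^{9d_0}$, and so
\begin{equation}\label{budget}
t^g\chi<e^{10d_0}.
\end{equation}
If $\dim Z\ge n_0$, Theorem \ref{B} gives $\chi\ge2^{\sqrt g/2002}>e^{\sqrt g/3000}$. Hence $\dim Z<n_0$. In both cases $(A,D)$ is log canonical outside $Z$, and $v(D)\ge a_v$ for some $v$ centred in $Z$. Let $\Delta$ and $\F$ be given by Proposition \ref{enlarge} with $j=4d_0$.

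Suppose first that $\dim\operatorname{Supp}\F<d_0$. Expand the Hilbert polynomial of $\F$ around $t$, and bound each coefficient by applying Lemma \ref{positive} to $\J(\Delta)$. With Nadel vanishing, this gives
\[M^{4d_0-1}\le\chi(\F\otimes L^{12d_0})\le t^g\chi\sum_{i<d_0}\binom gi(12d_0)^i\le t^g\chi\,g^{3d_0/2}.\]
As $M\ge\sqrt g$, we get $t^g\chi\ge g^{(d_0-1)/2}$, contrary to \eqref{budget}.

So $\dim\operatorname{Supp}\F\ge d_0$. Replace $\Delta$ by its smallest multiple whose non-klt locus has dimension $\ge d_0$. The new pair is log canonical outside a set of dimension $<d_0$. Among its log canonical centres of dimension $\ge d_0$, choose one, $Y$, of least dimension $d$. Then $d<n_0$.

We now break ties in the usual way. Scale $\Delta$ down slightly, and add a small multiple of a general divisor containing $Y$ in a high power of $L$, so that $Y$ remains a log canonical centre. The class of $\Delta$ is still $t'\l$ with $t'<t$. Outside a set of dimension $<d_0$, the pair is now log canonical with $Y$ as its only centre. There are three cases.

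\emph{(a) $d_0\le d<4d_0$.} For large $d$ we have $(d+1)!\le(d/2)^d$. So Theorem \ref{C} gives
\[t^g\chi\ge(g/d^2)^d\ge22500^{\,d_0}>e^{10d_0}.\]

\emph{(b) $4d_0\le d\le3\sqrt g$.} Apply Proposition \ref{middle} with $j=d$. Then $r\ge\sqrt g/5$, and the base of the power in \eqref{midbound} is at least $\frac{\sqrt g}{5e}(3d_0/g)^{5/8}$. This exceeds $e^3$ for large $g$, so $t^g\chi\ge e^{12d_0}$.

\emph{(c) $3\sqrt g<d<n_0$.} Apply Proposition \ref{middle} with $j\equiv d\pmod\sigma$ chosen in the interval $(3\sqrt g-\sigma,3\sqrt g\,]$. Then $j-d_0\ge\sqrt g$, $q+j\ge2000\sqrt g$, and $r\ge(q+j)/(5\sqrt g)$. The base in \eqref{midbound} is at least $2000^{3/8}/(5e)>1.2$. Hence $t^g\chi\ge1.2^{\sqrt g}>e^{10d_0}$.

Each case contradicts \eqref{budget}. \qed

\begin{remark}\label{examples}
(a) The bound in Theorem \ref{A} cannot exceed $2^{g-1}$. Take a simple principally polarized abelian variety $(B,\Theta)$ and a point $x$ of order two. The image $E$ of $\Theta$ in $B/\langle x\rangle$ pulls back to $\Theta+\Theta_x$. So $E$ has degree $2^{g-1}$ and is not normal.

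(b) Nor is $2^{g-1}$ the right bound in every dimension: for $g=3$, Pareschi's bound is optimal. The curve $C:y^2=x^9-1$ is a triple cover of $C':y^2=u^3-1$, totally ramified at three points $p_1,p_2,p_3$. Its Prym threefold carries an induced polarization of degree $3$. It is simple, because it has the primitive CM type $\{1,2,4\}$ for $\Q(\zeta_9)$.

Let $E$ be the fibre through $p_1+p_2+p_3$ of the norm map from $\Theta\subset\mathrm{Pic}^3C$ to $\mathrm{Pic}^3C'$. It is a divisor in this polarization. Its pull-back to the crepant resolution $C^{(3)}\to\Theta$ has local equation $w_1^3+w_2^3+w_3^3=0$ at $p_1+p_2+p_3$. So $(\Theta,E)$ is not purely log terminal. By inversion of adjunction (\cite[Theorem 5.50]{KM}), $E$ does not have rational singularities.

(c) The exponent $\sqrt g$ enters the proof twice: through the factor $(d+1)!$ in Theorem \ref{C}, and through the bound $\sigma\le\sqrt{2g}$.
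\end{remark}

\end{document}
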